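\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\An}{\mathscr A}
\newcommand{\Bn}{\mathscr B}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Mat}{\mathrm M}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\title{On the $p$-adic limits of crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

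\begin{abstract}
A $p$-adic representation of the absolute Galois group of a finite extension
$K/\QQ_p$ is tamely semistable if it becomes semistable over a tamely ramified
extension of $K$. This condition appears in the work of Coleman and Stein on
the question of which modular eigenforms are $p$-adic limits of eigenforms of
finite slope. We prove that every tamely semistable representation, for any
$p$, any $K$ and any dimension, is a $p$-adic limit of crystalline
representations. This includes representations of supercuspidal type, which are
not trianguline. We give two applications. The first is an analogue, for tame
supercuspidal types and in all weights, of the very generic case of the
Breuil--Buzzard--Emerton conjecture. The second approximates automorphic Galois
representations that are supercuspidal of depth zero above $p$ by global
representations that are crystalline above $p$.
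\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $K/\QQ_p$ be a finite extension with absolute Galois
group $G_K$, and let $n\in\ZZ_{\geqslant1}$. By a representation we mean a
continuous homomorphism $\rho:G_K\to\GL_n(L)$, with $L/\QQ_p$ finite. We call
$\rho$ \emph{tamely semistable} if it becomes semistable over a finite tamely
ramified extension of $K$. We call $\rho$ a \emph{limit of crystalline
representations} if there are a finite extension $L'/L$ and crystalline
representations $\rho_\nu:G_K\to\GL_n(L')$ that converge to $\rho$ uniformly.

If the Hodge--Tate weights of the $\rho_\nu$ are bounded, or grow sufficiently
slowly, then the limit is again crystalline (see \cite{Ber04,Liu07,Gao19}). In
general it is not. If $\chi$ is the cyclotomic character and $p$ is odd, then
$\chi^{p^\nu}$ tends to the Teichm\"uller character. On the other hand, a
crystalline character of $G_{\QQ_p}$ is a power of $\chi$ on inertia, so a
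wildly ramified character of $G_{\QQ_p}$ of finite order is not a limit of
crystalline characters. This leads to the following question.

\begin{question}\label{Q}
Is every tamely semistable representation a limit of crystalline
representations?
\end{question}

\subsection{The main result}
We show that the answer is yes.

\begin{theorem}\label{MAIN}
Every tamely semistable representation $\rho:G_K\to\GL_n(L)$ is a limit of
crystalline representations $\rho_\nu$. If $\rho$ has regular Hodge--Tate
weights then the $\rho_\nu$ can be chosen to have regular Hodge--Tate weights.
\end{theorem}

So, after a finite extension of scalars, a stable lattice in $\rho$ is
congruent modulo any power of $p$ to a lattice in a crystalline representation.

Crystalline points are known to be Zariski dense in local deformation spaces
(see \cite{Che13,Nak14,BIP23}), but this does not determine their $p$-adic
closure. The earlier cases of question~\ref{Q} that we know of come from
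families of trianguline representations, such as those in \cite{Che13,Nak14}.
In particular, Chitrao, Ghate, and Yasuda write two-dimensional semistable
representations of $G_{\QQ_p}$ as explicit limits of crystalline ones in
\cite{CGY21}. Such families miss, for instance, every de Rham representation of
dimension $n>1$ whose Weil--Deligne representation is absolutely irreducible.

\begin{corollary}
If $n<p-1$ then every de Rham representation $G_K\to\GL_n(\QQ_p)$ is a limit of
crystalline representations.
\end{corollary}

\begin{proof}
Inertia acts on $D_{\mathrm{pst}}$ through a finite subgroup of
$\GL_n(\QQ_p^{\mathrm{nr}})$. This group has no element of order $p$, so the
representation is tamely semistable.
\end{proof}

Our next result concerns reductions modulo $p$. Let $V$ be a two-dimensional de
Rham representation of $G_{\QQ_p}$ with distinct Hodge--Tate weights, whose
Weil--Deligne representation is tamely ramified and absolutely irreducible. Let
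$\pi'=p^{1/(p^2-1)}$. Then $D_{\mathrm{cris}}(V|_{G_{\QQ_p(\pi')}})$ has a
basis $x_1$, $x_2=\varphi(x_1)$ such that, for suitable integers $j_1,j_2$, the
vectors $(\pi')^{j_i}x_i$ form a basis of $D_{\mathrm{dR}}(V)$ (see the proof
of lemma~\ref{COMPARE}). We define $c(V)\in\mathbb P^1(L)$ by requiring that
the Hodge line be spanned by
\[
 c(V)\,(\pi')^{j_1}x_1+(\pi')^{j_2}x_2 .
\]

\begin{theorem}\label{RED}
Suppose that $p\geqslant11$ and that the semisimplified reduction $\overline V$
is reducible, and equal on inertia to a twist of
$\overline\chi^{\,l+1}\oplus1$ with $2\leqslant l\leqslant p-5$. Then
\[
 v_p(c(V))\in\ZZ\cup(\tfrac l2+\ZZ).
\]
\end{theorem}

There is no restriction on the weights. The corresponding statement about the
slopes of crystalline representations is a case of a conjecture of Breuil,
Buzzard, and Emerton (conjecture~4.1.1 in \cite{BG16}). It is proved by Liu,
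Truong, Xiao, and Zhao in \cite{LTXZ}, and we deduce theorem~\ref{RED} from
their result.

\subsection{Relation to automorphic forms}
Prompted by a question of Jochnowitz, Coleman and Stein study in \cite{CS04}
which eigenforms of infinite slope are $p$-adic limits of eigenforms of finite
slope. They prove that Teichm\"uller twists of finite slope forms are such
limits, and they give a form that is not. They also record a suggestion of
Mazur that tame semistability at $p$ might be a necessary condition.
Question~\ref{Q} asks for sufficiency, locally and in every dimension. We do
not treat necessity here. We do prove the following global statement.

\begin{theorem}\label{GLOBAL}
Let $p\geqslant n$, and let $M$ be an imaginary CM field in which every
$p$-adic place of the maximal real subfield $M^+$ splits. Let $\Pi$ be a
regular algebraic, conjugate self-dual, cuspidal automorphic representation of
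$\GL_n(\mathbb A_M)$, with $p$-adic Galois representation $r$. Let $\Sigma$ be
a finite set of places of $M^+$, containing those above $p$ and $\infty$,
outside which $M$ and $\Pi$ are unramified. Suppose that
\begin{enumerate}[leftmargin=*]
\item the restriction of $r$ to $G_{M(\mu_{p^\infty})}$ is absolutely
irreducible;
\item for each $v\mid p$, the Langlands parameter of $\Pi_v$ is on inertia a
sum of $n$ distinct tame characters (for example, $\Pi_v$ is supercuspidal of
depth zero).
\end{enumerate}
Then $r$ is a uniform limit of representations $r_\nu$ of $G_M$ that are
unramified outside $\Sigma$, satisfy $r_\nu^c\cong r_\nu^\vee\otimes\chi^{1-n}$,
and are crystalline with regular Hodge--Tate weights at all places above $p$.
\end{theorem}

The conjectures of Fontaine--Mazur and Langlands predict that the $r_\nu$ come
from automorphic representations that are unramified above $p$. We do not prove
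this.

\subsection{The method}
We describe $\rho$ by a connection on a closed annulus whose two boundary
circles are glued by Frobenius. This is a truncation of Kisin's
$(\varphi,N_\nabla)$-module from \cite{Kis06}. Tameness makes the connection
triangular, with exponents in $\ZZ_{(p)}$, even when Frobenius preserves no
flag. We replace the exponents by integers that are $p$-adically close to them
and far apart as real numbers. For a suitable choice the residue theorem forces
the new connection to have trivial monodromy, and an estimate of small
denominators lets us glue it again.

Several ingredients are standard. The Galois action is recovered from a Taylor
series as in \cite{Liu08}, in a coordinate taken from the prismatic setting of
\cite{DL21}. Proposition~\ref{CONT} is a form of the openness of the \'etale
locus (see \cite{KL15}). Lemma~\ref{NORMAL} is a triangular case of the
$p$-adic Fuchs theorem of \cite{CM97}, made uniform in the exponents.

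\section{Notation}\label{secnot}

Let $K_0$ be the maximal unramified subfield of $K$, and let $e=[K:K_0]$ and
$f=[K_0:\QQ_p]$. Fix a uniformizer $\pi$ with minimal polynomial $E(u)$ over
$K_0$. We assume that $L$ contains all conjugates of $K$. The coefficient ring
$A$ is always $L$, the dual numbers $L[\epsilon]$, or a Tate algebra over $L$.

For a closed interval $J\subset(0,\infty)$ with rational endpoints, let $\An_J$
be the completed tensor product over $\QQ_p$ of $A$ with the ring of analytic
functions over $K_0$ on the annulus $v_p(u)\in J$. Fix a rational number $s$
with $\frac1{pe}<s<\frac1e$, and write
\[
 \An=\An_{[s,ps]},\qquad \An_\out=\An_{[s,s]},\qquad \An_\inn=\An_{[ps,ps]}.
\]
The norm on $\An$ is the maximum of the norms on the two boundary circles, and
$E$ is a unit on both circles. Let $\theta=u\frac{d}{du}$. Let
$\varphi:\An_\inn\to\An_\out$ be the $A$-linear map which is the Frobenius on
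$K_0$ and sends $u$ to $u^p$. An equation involving $\varphi$ is always meant
on the outer circle.

The ring $\An_J$ is a product indexed by the embeddings $\sigma:K_0\to L$. We
label these by $\ZZ/f\ZZ$, so that $\varphi$ maps the factor $\sigma-1$ to the
factor $\sigma$. The zeros of $E$ on the factor $\sigma$ are the points
$z_\kappa=\kappa(\pi)$, where $\kappa:K\to L$ extends $\sigma$.

We identify $u$ with $[\pi^\flat]\in A_{\inf}$. For $g\in G_K$ we have
\[
 g(u)=u[\varepsilon_g]=u(1+E(u)y_g),\qquad
 \varepsilon_g\in\ZZ_p(1),\quad y_g\in A_{\inf}.
\]
Let $\Bn\supset\An$ and $\Bn_\out\supset\An_\out$ be the completions of
$A_{\inf}[1/pu]$ for the corresponding Gauss norms, with coefficients extended
to $A$. The group $G_K$ acts on them continuously by isometries. The ring
$B^+_{\mathrm{rig}}=\bigcap_i\varphi^i(B^+_{\mathrm{cris}})$ embeds in $\Bn$.
We use the following facts, for which see \cite{FF18}, section~6 of
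\cite{KL15}, and section~3 of \cite{Ber02}.

\begin{enumerate}[leftmargin=*,label=(B\arabic*)]
\item\label{B1} The sequence
$0\to A\to\Bn\xrightarrow{1-\varphi}\Bn_\out\to0$ is exact.
\item\label{B2} Fontaine's element $t$ is $E$ times a unit of $\Bn$, and the
$E$-adic completion of $\Bn$ is $B^+_{\mathrm{dR}}\otimes A$ if $A$ is finite
over $L$.
\item\label{B3} If $A=L$, and $\Xi\in\Mat_n(\Bn)$ satisfies
$\varphi(\Xi)=\Xi C$ with $C\in\GL_n(K_0\otimes L)$, then $\Xi$ has entries in
$B^+_{\mathrm{rig}}\otimes L$.
\item\label{B4} The comparison isomorphism of a semistable representation is
defined over $B^+_{\mathrm{rig}}[1/t][\ell]$. Here $\varphi(\ell)=p\ell$,
$g(\ell)=\ell+\log[\varepsilon_g]$, $N=-d/d\ell$, and $\ell$ maps to
$\log(u/\pi)$ in $B_{\mathrm{dR}}$.
\end{enumerate}

\section{Glued connections}\label{secglued}

In this section we attach Galois representations to connections on the annulus,
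and we show that this construction is continuous.

A \emph{glued connection} over $A$ is a pair of matrices
$G\in E^{-1}\Mat_n(\An)$ and $P\in\GL_n(\An_\out)$ such that
\begin{equation}\label{horiz}
 \theta P+GP=pP\varphi(G).
\end{equation}
It describes the connection $\theta+G$ and the Frobenius $P\varphi$ on column
vectors. A change of basis $Y$ replaces it by
\[
 G^Y=Y^{-1}GY+Y^{-1}\theta Y,\qquad P^Y=Y^{-1}P\varphi(Y).
\]
We write $(G_\nu,P_\nu)\to(G,P)$ if $EG_\nu\to EG$ and $P_\nu\to P$. This can
be checked on the boundary circles.

\subsection{The Galois action}
Let $y$ be a variable and let $u'=u(1+Ey)$. If $\delta>1$ is close enough to
$1$, then $u\mapsto u'$ defines a map $\An\to\An\langle y/\delta\rangle$ and
$E(u')/E(u)$ is a unit of the target, because $u$ and $E$ have norm less than
$1$. The \emph{Taylor matrix} $T\in\Mat_n(\An[\![y]\!])$ is the solution of
\[
 \partial_yT=T\widetilde G,\quad T|_{y=0}=1,\qquad\text{where }
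 \widetilde G=\frac{E(u)G(u')}{1+Ey}\in\Mat_n(\An\langle y/\delta\rangle).
\]
We say that $(G,P)$ is \emph{convergent} if
$T\in\GL_n(\An\langle y/\delta\rangle)$ for some $\delta>1$.

\begin{lemma}\label{TAYLOR}
If $(G_\nu,P_\nu)\to(G,P)$ and $(G,P)$ is convergent, then $(G_\nu,P_\nu)$ is
convergent for large $\nu$, and $T_\nu\to T$ in $\GL_n(\An\langle y\rangle)$.
\end{lemma}

\begin{proof}
Consider the operator $\mathcal D=\partial_y+\widetilde G$ on
$\Mat_n(\An\langle y/\delta\rangle)$. The coefficient of $y^i$ in $T$ is the
value of $\mathcal D^i(1)/i!$ at $y=0$. Since
$\mathcal D=T^{-1}\circ\partial_y\circ T$, the spectral radius of $\mathcal D$
is at most $p^{-1/(p-1)}/\delta$. Fix $1<\delta'<\delta$. For some $i_0$ we
have $\|\mathcal D^{i_0}\|<(p^{-1/(p-1)}/\delta')^{i_0}$, and the same holds
for $\mathcal D_\nu$ when $\nu$ is large. So the coefficient of $y^i$ in
$T_\nu$ has norm $O((\delta')^{-i})$, uniformly in $\nu$. Each coefficient
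converges, so $T_\nu\to T$ on every disk of radius less than $\delta'$.
\end{proof}

Let $(G,P)$ be convergent, and let $T_g\in\GL_n(\Bn)$ be the value of $T$ at
$y=y_g$. Then
\begin{equation}\label{cocycle}
 T_{g_1g_2}=T_{g_1}\,g_1(T_{g_2}),\qquad T_g\,g(P)=P\,\varphi(T_g).
\end{equation}
To see this, write $T=T(u,u')$, and let $T^\varphi$ be its twist by the
Frobenius of $K_0$. We have
\[
 T(u,u'')=T(u,u')T(u',u''),\qquad T(u,u')P(u')=P(u)T^\varphi(u^p,(u')^p),
\]
because in each case both sides solve the same initial value problem (by
equation~\eqref{horiz} in the second case). The substitutions involved
converge. In the first identity, the $y$-coordinate of $(u,u'')$ is an integral
polynomial in $u$ and the other two $y$-coordinates. In the second, the
$y$-coordinate of $(u^p,(u')^p)$ is $((1+Ey)^p-1)/\varphi(E)$. It has norm at
most $1$, since $v_p(E)=es>\frac1p$ and $v_p(\varphi(E))=1$ on the outer circle.

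A \emph{trivialization} of $(G,P)$ is a matrix $U\in\GL_n(\Bn)$ with
$P\varphi(U)=U$. By \ref{B1} it is unique up to right multiplication by
$\GL_n(A)$. By \ref{B1} and equation~\eqref{cocycle},
\begin{equation}\label{rho}
 \rho(g)=U^{-1}T_g\,g(U)
\end{equation}
defines a continuous homomorphism $\rho:G_K\to\GL_n(A)$. We call it the
associated representation. Its formation commutes with changes of basis and
with changes of $A$.

\begin{proposition}\label{CONT}
Let $(G,P)$ be convergent, with a trivialization $U$ and associated
representation $\rho$. If $(G_\nu,P_\nu)\to(G,P)$ then, for large $\nu$, there
are trivializations $U_\nu$ whose associated representations converge uniformly
to $\rho$.
\end{proposition}

\begin{proof}
Write $U^{-1}P_\nu\varphi(U)=1+H$, so that $H\to0$ as $\nu\to\infty$. By
\ref{B1} and the open mapping theorem, $H=X-\varphi(X)$ with
$\|X\|=O(\|H\|)$. Then
\[
 (1+X)^{-1}(1+H)\varphi(1+X)=1+O(\|H\|^2).
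\]
Iterating this gives trivializations $U_\nu\to U$. Now apply
lemma~\ref{TAYLOR} and equation~\eqref{rho}, noting that $\|y_g\|\leqslant1$.
\end{proof}

\subsection{A criterion for being crystalline}
A glued connection over $L$ is \emph{meromorphically trivial} if
$\theta Z+GZ=0$ for some $Z\in\GL_n(\An[1/E])$. In that case $P\varphi(Z)$ is
also horizontal, so $P\varphi(Z)=ZC$ with $C\in\GL_n(K_0\otimes L)$.

\begin{lemma}\label{CRYS}
If $(G,P)$ is convergent and meromorphically trivial, and has a trivialization
$U$, then $\rho$ is crystalline and $C$ is a matrix of its crystalline
Frobenius. Its Hodge--Tate weights at $\kappa$ are, up to sign, the eigenvalues
of the residue of $G\,du/u$ at $z_\kappa$.
\end{lemma}

\begin{proof}
Let $\Xi=U^{-1}Z$. Then $\varphi(\Xi)=\Xi C$, so \ref{B2} and \ref{B3}, applied
to $t^j\Xi$ for large $j$, show that $\Xi$ has entries in
$B_{\mathrm{cris}}\otimes L$. Since $Z$ is horizontal we have $T_g\,g(Z)=Z$,
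and hence $\rho(g)g(\Xi)=\Xi$. So the columns of $\Xi$ span a free
$K_0\otimes L$-submodule of $D_{\mathrm{cris}}(\rho)$ of rank $n$. By \ref{B2},
the weights are given by the elementary divisors of $Z$ at $z_\kappa$. These
are the negatives of the eigenvalues of the residue, because a lattice in
$L(\!(w)\!)^n$ that is stable under $w\frac d{dw}$ is graded.
\end{proof}

\section{Tamely semistable representations}\label{sectame}

In this section we translate theorem~\ref{MAIN} into a statement about glued
connections.

\subsection{Tame data}
Fix $h\in\ZZ_{\geqslant1}$. A \emph{tame datum} over $A$ consists of the
following.
\begin{enumerate}[leftmargin=*]
\item For each $\sigma$, a diagonal matrix $\alpha_\sigma$ with entries in
$\ZZ_{(p)}\cap[0,1)$, and a nilpotent $N_\sigma\in\Mat_n(A)$ commuting with it.
We write $m_\sigma=\lfloor p\alpha_\sigma\rfloor$.
\item For each $\sigma$, a matrix $F_\sigma\in\GL_n(A)$ such that
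\[
 \alpha_\sigma F_\sigma=F_\sigma(p\alpha_{\sigma-1}-m_{\sigma-1}),\qquad
 N_\sigma F_\sigma=pF_\sigma N_{\sigma-1}.
\]
\item For each $\kappa$, a matrix $g_\kappa\in\GL_n(A)$ and a diagonal matrix
$h_\kappa$ with entries in $\{0,\ldots,h\}$.
\end{enumerate}
We often drop the index $\sigma$. The matrices $R=\alpha+N$ and
$P=(F_\sigma u^{m_{\sigma-1}})_\sigma$ satisfy equation~\eqref{horiz}. Let
\[
 \Lambda_\kappa=(u/z_\kappa)^{-R}\,g_\kappa\,(u-z_\kappa)^{h_\kappa}\,
 A[\![u-z_\kappa]\!]^n .
\]
This lattice depends on $(g_\kappa,h_\kappa)$ only through the decreasing
filtration of $A^n$ in which the $i$th column of $g_\kappa$ has degree
$-h_{\kappa,i}$. A \emph{frame} is a matrix
$Y\in\Mat_n(\An)\cap\GL_n(\An[1/E])$ whose columns generate every
$\Lambda_\kappa$. Frames exist if $A$ is finite over $L$, because projective
modules of constant rank over $\An$ are then free.

The lattice $\Lambda_\kappa$ is stable under $(u-z_\kappa)(\theta+R)$, so
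$(R^Y,P^Y)$ is a glued connection. Its Taylor matrix is
$Y(u)^{-1}(1+Ey)^RY(u')$. This matrix and its inverse converge on a disk of
radius greater than $1$ over both boundary circles, so $(R^Y,P^Y)$ is
convergent.

\begin{lemma}\label{FRAME}
Let $Y$ be a frame, and let $Q_{\kappa,\nu}\in\GL_n(A[\![u-z_\kappa]\!])$ tend
to $1$ coefficientwise. For large $\nu$, the lattices
$Q_{\kappa,\nu}\Lambda_\kappa$ have a frame $Y_\nu$, and $Y_\nu\to Y$.
\end{lemma}

\begin{proof}
Let $Q_\nu$ be the polynomial matrix of degree less than $eh$ that is congruent
to $Q_{\kappa,\nu}$ modulo $(u-z_\kappa)^h$ for all $\kappa$. Then $Q_\nu\to1$
in $\GL_n(\An)$, and we take $Y_\nu=Q_\nu Y$.
\end{proof}

\begin{lemma}\label{COMPARE}
Let $A$ be $L$ or $L[\epsilon]$. Let $V=A^n$ be a tamely semistable
representation such that the jumps of the filtration on $D_{\mathrm{dR}}(V)$
lie in $[-h,0]$. Then $V$ is associated with $(R^Y,P^Y)$ for some tame datum,
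frame, and trivialization.
\end{lemma}

\begin{proof}
For $d$ prime to $p$, choose a root $u^{1/d}\in A_{\inf}$, and let $\pi'$ be
its image in $\CC_p$. Every finite tame extension of $K$ lies in an unramified
extension of some $K(\pi')$, so we can choose $d$ such that $V$ is semistable
over $K(\pi')$. Let $\omega(g)=g(\pi')/\pi'\in K_0^{\mathrm{nr}}$. Then
$g(u^{1/d})=\omega(g)[\varepsilon_g]^{1/d}u^{1/d}$.

Let $D=D_{\mathrm{st}}(V|_{G_{K(\pi')}})$. The eigenspaces of inertia on
$K_0^{\mathrm{nr}}\otimes_{K_0}D$ are stable under $G_{K(\pi')}$, so they
descend to $D$. This gives $D=\bigoplus_{0\leqslant j<d}D_j$, with
$g(x)=\omega(g)^{-j}x$ for $x\in D_j$ and $g\in G_K$. The operator $N$
preserves $D_j$, and $\varphi$ maps $D_j$ to $D_{pj\bmod d}$. A choice of bases
of the $\sigma$-components of the $D_j$ defines $N$ and $F$, and it defines
$\alpha$, with entries $j/d$. The corresponding vectors $(\pi')^jx$ form a
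basis of $D_{\mathrm{dR}}(V)$. We let $(g_\kappa,h_\kappa)$ describe the Hodge
filtration in this basis. All the modules involved are free over $A$, by the
exactness of Fontaine's functors.

For $x\in D_j$, let $\xi(x)=u^{j/d}\exp(\ell N)x$. The vector $\exp(\ell N)x$
is the value of $x$ at $\ell=0$. So, by \ref{B2} and \ref{B4}, $\xi$ sends our
basis to a basis of $V\otimes_A\Bn[1/E]$. We have
\[
 g\,\xi(x)=\xi\big([\varepsilon_g]^{j/d+N}x\big),\qquad
 \varphi\,\xi(x)=u^{\lfloor pj/d\rfloor}\xi(\varphi x).
\]
Hence in this basis $g$ has matrix $(1+Ey_g)^R$ and $\varphi$ has matrix $P$.
Over $B_{\mathrm{dR}}$ we have $\xi(x)=(u/\pi)^{j/d+N}(\pi')^jx$. So the lattice
\[
 V\otimes B_{\mathrm{dR}}^+
 =\mathrm{Fil}^0(D_{\mathrm{dR}}(V)\otimes_KB_{\mathrm{dR}})
\]
is generated by the $\Lambda_\kappa$. By \ref{B2}, changing the basis by a
frame $Y$ gives a basis of $V\otimes_A\Bn$. The standard basis of $V$, written
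in this basis, is the required trivialization.
\end{proof}

\subsection{Reformulation of theorem~\ref{MAIN}}
Let $\ttt$ be the $A$-module of tuples $(\eta_\sigma)_\sigma$ of diagonal
matrices. Let $\nn$ be the $A$-module of tuples $(x_\sigma)_\sigma$ of strictly
upper triangular matrices such that $x_\sigma$ commutes with $\alpha_\sigma$.
Write $(\Ad F(x))_\sigma=F_\sigma x_{\sigma-1}F_\sigma^{-1}$. We call a tame
datum \emph{adapted} if it has the following properties.
\begin{enumerate}[leftmargin=*,label=(A\arabic*)]
\item\label{A1} Each $F_\sigma$ is a monomial matrix. We write $i^-$ for the
column of the non-zero entry in its $i$th row.
\item\label{A2} We have $N\in\nn$ and $\Ad F(\nn)=\nn$, and the following map
is surjective:
\[
 \nn\oplus\ttt\to\nn,\qquad(x,\eta)\mapsto x-p\Ad F(x)-[\eta,N].
\]
\item\label{A3} There are integers
$\gamma_{\sigma,1}<\cdots<\gamma_{\sigma,n}$ such that, for all $\sigma$ and
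all $i<k$,
\[
 k^-<i^-\qquad\text{or}\qquad
 p(\gamma_{\sigma-1,k^-}-\gamma_{\sigma-1,i^-})
 >\gamma_{\sigma,k}-\gamma_{\sigma,i}.
\]
\item\label{A4} Each $\sigma$ has an extension $\kappa(\sigma)$ for which
$g_{\kappa(\sigma)}$ is upper triangular and unipotent.
\end{enumerate}

\begin{proposition}\label{APPROX}
Let $A$ be $L$ or a Tate algebra, and consider an adapted datum over $A$ with a
frame $Y$. Then $(R^Y,P^Y)$ is a limit of glued connections over $A$ whose
specializations at all $L$-points of $A$ are meromorphically trivial. If each
$h_\kappa$ has distinct entries then, for each of these connections, the
residue at each $z_\kappa$ has distinct eigenvalues.
\end{proposition}

We deduce theorem~\ref{MAIN} from this proposition in section~\ref{secadapt},
and we prove the proposition in section~\ref{secproof}.

\section{Reduction to adapted data}\label{secadapt}

\begin{lemma}\label{DENSE}
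Consider a tame datum over $L$. There are arbitrarily small perturbations of
$F$, with the rest of the datum unchanged, for which the datum becomes adapted
after a constant change of basis over a fixed finite extension $L'/L$.
\end{lemma}

\begin{proof}
The maps $F_\sigma$ permute the eigenspaces of the $\alpha_\sigma$ in cycles.
Consider a cycle, of length $fl$ say, and an eigenspace $D'$ in it with
$\sigma=0$. Going once around the cycle gives an automorphism $\Phi$ of $D'$
with $N\Phi=q\Phi N$, where $q=p^{fl}$. By altering the last map of the cycle
we can replace $\Phi$ by any invertible solution of this linear equation.

Ask that no two of the eigenvalues of $\Phi$ on $\ker N$, listed with
multiplicity, have ratio $q^j$ with $|j|\leqslant n$. This condition is Zariski
open. It can be satisfied by a $\Phi$ that is diagonal in a Jordan basis of
$N$. So it holds after an arbitrarily small perturbation. Let $L'$ be the
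compositum of the extensions of $L$ of degree at most $n$. Every eigenvalue of
$\Phi$ on $D'$ has the form $q^j\lambda$, with $0\leqslant j<n$ and $\lambda$
an eigenvalue on $\ker N$. Grouping them according to $\lambda$ splits
$D'\otimes L'$ into $\Phi$-stable Jordan blocks of $N$. On each of these the
eigenvalues are $\lambda,q\lambda,q^2\lambda,\ldots$. So $\Phi$ has an
eigenbasis. If $v,v'$ are members of it, with eigenvalues $\lambda,\lambda'$,
then $\lambda'=q\lambda$ if and only if $Nv'$ is a non-zero multiple of $v$.

To each such $v$ we attach the \emph{string} $v,Fv,\ldots,F^{fl-1}v$. Number
the strings of all cycles by consecutive integers, in such a way that $N$ maps
each string into an earlier one or to zero. For $0\leqslant\sigma<f$, the
vectors $F^{\sigma+fj}v$ with $0\leqslant j<l$ form a basis of the component
$\sigma$. We give $F^{\sigma+fj}v$ the label $\gamma=3n\beta+j$, where $\beta$
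is the number of its string, and we order the basis by these labels. Property
\ref{A1} is clear.

We have $N\in\nn$. The module $\nn$ is a direct sum indexed by the pairs of
strings $v<v'$ in a common cycle, and each summand is a sum of $fl$ lines that
$\Ad F$ permutes cyclically. On such a summand $(p\Ad F)^{fl}$ is the scalar
$q\lambda/\lambda'$. So $1-p\Ad F$ is bijective on it unless $Nv'$ is a
non-zero multiple of $v$. In that case the summand lies in $[\ttt,N]$, because
the non-zero entries of $N_\sigma$ form disjoint chains. This proves \ref{A2}.

Let $i<k$. If they lie in strings whose numbers differ by $\beta\geqslant1$,
then both differences in \ref{A3} are within $n-1$ of $3n\beta$, and the second
alternative holds. If they lie in the same string, then the two differences are
equal, unless $\sigma=0$ and $i$ is the first vector of the string. In that
case $k^-<i^-$. This proves \ref{A3}.

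Finally, by the Bruhat decomposition, every filtration is split by the columns
of some upper triangular unipotent matrix. So \ref{A4} holds after permuting
the entries of $h_{\kappa(\sigma)}$.
\end{proof}

\begin{proof}[Proof that proposition~\ref{APPROX} implies theorem~\ref{MAIN}]
After twisting by a power of $\chi$, lemma~\ref{COMPARE} shows that $\rho$ is
associated with some $(R^Y,P^Y)$. Perturbing $F$ does not affect $R$ or $Y$. So,
by lemma~\ref{DENSE} and proposition~\ref{APPROX}, $(R^Y,P^Y)$ lies in the
closure of the set of meromorphically trivial glued connections over $L'$.
Proposition~\ref{CONT} and lemma~\ref{CRYS} now give both assertions of the
theorem.
\end{proof}

\section{Triangular differential equations}\label{secode}

In this section we prove two lemmas. The first gives a criterion for trivial
monodromy, and the second gives normal forms that are uniform in the exponents.

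\begin{lemma}\label{RESIDUE}
Let $z\in L^\times$ and $\mathscr O=L[u,u^{-1},(u-z)^{-1}]$. Let
$G\in\Mat_n(\mathscr O)$ be upper triangular, and suppose that each operator
$\theta+G_{ii}$ kills a unit of $\mathscr O$. For each
$\zeta\in\{0,z,\infty\}$, suppose given an upper triangular rational change of
basis after which the connection has at most a logarithmic pole at $\zeta$. Let
$o_i(\zeta)$ be the order at $\zeta$ of the solution of the $i$th diagonal
equation in that basis. Suppose that, for all $i<k$,
\[
 o_k(\zeta)>o_i(\zeta)\quad\text{for at least two of the three points }\zeta.
\]
Then $\theta Z+GZ=0$ for some upper triangular $Z\in\GL_n(\mathscr O)$.
\end{lemma}

\begin{proof}
We use induction on $n$. We may assume that the subconnection with indices
$1,\ldots,n-1$ and the quotient with indices $2,\ldots,n$ are trivial over
$\mathscr O$. We must lift a solution of the quotient whose last coordinate is
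non-zero. By variation of constants this amounts to integrating a differential
$\Omega\in\mathscr O\,du$, which is possible if its three residues vanish. By
the residue theorem it is enough to show that the residue at $\zeta$ vanishes
when $o_n(\zeta)>o_1(\zeta)$. This follows if the connection is trivial over
$L(\!(w)\!)$, where $w$ is a local parameter at $\zeta$.

Work in the given basis at $\zeta$, and let $o=o_n(\zeta)$. For any
$b\in L[\![w]\!]$, the operator $w\frac d{dw}+b$ is surjective on
$w^oL[\![w]\!][\log w]$. Solving from the last row upwards, we get a solution
of the quotient with entries in this module and with non-zero last coordinate.
It contains no logarithms, since the quotient is trivial. As $o>o_1(\zeta)$,
the first diagonal operator is bijective on $w^oL[\![w]\!]$. So this solution
lifts to a solution over $L(\!(w)\!)$. Together with the solutions of the
subconnection it forms a basis.
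\end{proof}

In the next lemma $A$ is $L$ or a Tate algebra, $\alpha$ and $N\in\nn$ come
from a tame datum, and $x$ is a variable point of $\nn$. All polynomials in $x$
have degree bounded independently of $\nu$, and they converge coefficientwise.
The index $\nu$ runs over the large integers and $\infty$.

\begin{lemma}\label{NORMAL}
Let $J'$ be a closed interval in the interior of $J$. Let $\lambda_\infty=\alpha$.
For finite $\nu$, let $\lambda_\nu\equiv\alpha\bmod p^\nu$ be diagonal integer
matrices whose entries have real size $O(p^\nu)$, and such that
$\lambda_{\nu,i}-\lambda_{\nu,k}\to\pm\infty$ for $i\neq k$. Let $C_\nu(x)$ be
strictly upper triangular matrices over $\An_J[x]$ that converge to
$C_\infty(x)=N+\psi(u)x$, where $\psi$ is a polynomial with $\psi(0)=1$.
Suppose that, for finite $\nu$, every specialization of
$\theta+\lambda_\nu+C_\nu(x)$ at an $L$-point of $A[x]$ has an upper triangular
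fundamental solution on the annulus $J$.

Then there are upper triangular unipotent matrices $S_\nu(x)$ over
$\An_{J'}[x]$, and polynomials $X_\nu(x)$ with values in $\nn$, such that
\[
 (\lambda_\nu+C_\nu)^{S_\nu}=\lambda_\nu+X_\nu,\qquad
 S_\nu\to S_\infty,\qquad X_\nu\to X_\infty .
\]
Moreover $S_\infty(0)=1$ and $X_\infty(x)=N+x+O(x^2)$.
\end{lemma}

\begin{proof}
We work on one factor $\sigma$ and drop $\nu$ from the matrices. For $i<k$, let
$\beta_\nu=\lambda_{\nu,i}-\lambda_{\nu,k}$. The $(i,k)$ entry of the required
equation is
\begin{equation}\label{entry}
 (\theta+\beta_\nu)S_{ik}-X_{ik}
 =-C_{ik}+\sum_{i<j<k}(S_{ij}X_{jk}-C_{ij}S_{jk}).
\end{equation}
We solve it by induction on $k-i$, shrinking the interval slightly at each
step. Write the right side as $\sum_{l\in\ZZ}c_lu^l$. By induction it converges
as $\nu\to\infty$. Let
\[
 S_{ik}=\sum_{l\neq-\beta_\infty,\,-\beta_\nu}\frac{c_l}{l+\beta_\nu}u^l,
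 \qquad
 X_{ik}=\begin{cases}-c_0&\text{if }\alpha_i=\alpha_k,\\
 0&\text{otherwise.}\end{cases}
\]
Note that $\beta_\infty\in(-1,1)$ is an integer only if $\alpha_i=\alpha_k$.

We claim that, for the $l$ in this sum and uniformly in $\nu$,
\begin{equation}\label{denom}
 p^{v_p(l+\beta_\nu)}=O(1+|l|).
\end{equation}
This holds for $\nu=\infty$, because $l+\beta_\infty$ is a non-zero rational
number with bounded denominator. If $v_p(l+\beta_\infty)<\nu$ then
$l+\beta_\nu$ has the same valuation as $l+\beta_\infty$. Otherwise
$p^\nu=O(1+|l|)$, so the non-zero integer $l+\beta_\nu$ has real size
$O(1+|l|)$. This proves the claim. On a smaller interval the terms $c_lu^l$
decay geometrically in $|l|$, uniformly in $\nu$. So equation~\eqref{denom}
shows that the series $S_{ik}$ converges uniformly in $\nu$. Each of its terms
converges as $\nu\to\infty$, and hence so does $S_{ik}$.

Equation~\eqref{entry} now holds, provided that $c=c_{-\beta_\nu}$ vanishes for
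finite $\nu$. It is enough to check this at each $L$-point. On the diagonal
block with indices $i,\ldots,k$, the matrix $S$ transforms the connection into
\[
 \theta+\lambda_\nu+X-c\,u^{-\beta_\nu}1_{ik},
\]
where $1_{ik}$ is the matrix unit in the corner. The entries of $\lambda_\nu$
are distinct, so conjugation by a constant unipotent matrix removes $X$ and
fixes $1_{ik}$. By hypothesis the resulting connection has a solution with last
coordinate $u^{-\lambda_{\nu,k}}$. So $c\,u^{-\lambda_{\nu,i}}$ lies in the
image of $\theta+\lambda_{\nu,i}$, and therefore $c=0$.

For $\nu=\infty$ and $x=0$ the recursion gives $S=1$ and $X=N$. The parts
$S_1,X_1$ that are linear in $x$ satisfy
$\theta S_1+[\alpha+N,S_1]+\psi x=X_1$. Take the coefficient of $u^0$ in the
entries with $\alpha_i=\alpha_k$. These coefficients of $S_1$ vanish by
construction, and $N$ commutes with $\alpha$. So $X_1=x$.
\end{proof}

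\section{Proof of proposition~\ref{APPROX}}\label{secproof}

\subsection{The exponents}
For each $\nu$, let $a_{\sigma,i}$ be the integer such that
\[
 a_{\sigma,i}\equiv-\alpha_{\sigma,i}\bmod p^\nu,\qquad
 0\leqslant a_{\sigma,i}-(p+2)p^\nu\gamma_{\sigma,i}<p^\nu,
\]
and let
\begin{equation}\label{defb}
 b_{\sigma,i}=p\,a_{\sigma-1,i^-}+m_{\sigma-1,i^-}.
\end{equation}
We regard $a$ and $b$ as diagonal matrices. Their entries have real size
$O(p^\nu)$. Since $\alpha_{\sigma,i}=p\alpha_{\sigma-1,i^-}-m_{\sigma-1,i^-}$,
we also have $b\equiv-\alpha\bmod p^\nu$. For $i<k$ we have
$a_k-a_i\to+\infty$, and the two alternatives of \ref{A3} give, respectively,
\begin{equation}\label{alt}
 b_k-b_i\to-\infty\qquad\text{or}\qquad(b_k-a_k)-(b_i-a_i)\to+\infty .
\end{equation}

\subsection{The connection}
Fix $\sigma$, and write $\kappa=\kappa(\sigma)$ and $z=z_\kappa$. By \ref{A2}
and \ref{A4}, the matrix $(u/z)^{-R}g_\kappa(u/z)^\alpha$ is upper triangular
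and unipotent. Truncate it modulo $(u-z)^h$ and multiply on the right by
$(u-z)^{h_\kappa}$. The result is an upper triangular polynomial matrix $W$,
with diagonal $(u-z)^{h_\kappa}$, whose columns generate $\Lambda_\kappa$. For
$x\in\nn$, let
\begin{equation}\label{defR}
 R_\nu(x)=R+W\Big(-a-\alpha+(a-b)\frac u{u-z}\Big)W^{-1}+(1-u/z)^h\,x .
\end{equation}
The middle term tends to $0$ as $\nu\to\infty$. The matrix $R_\nu(x)$ is upper
triangular, and its $i$th diagonal equation has the solution
$u^{a_i}(u-z)^{b_i-a_i}$.

We apply lemma~\ref{RESIDUE} at an $L$-point of $A[x]$. At $0$ the connection
is logarithmic in the given basis. At $z$ it is logarithmic in the basis $W$,
because $R^W$ has at most a simple pole and $(u-z)^hW^{-1}$ is a polynomial. At
$\infty$ the diagonal entries of $R_\nu(x)$ are regular, and the other entries
have poles of order at most some $j$ that is independent of $\nu$ and of the
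point. So the connection is logarithmic there in the basis
$\diag(u^{-ji})_i$. The orders are
\[
 o_i(0)=a_i,\qquad o_i(z)=b_i-a_i-h_{\kappa,i},\qquad o_i(\infty)=-b_i-ji .
\]
By equation~\eqref{alt}, the hypothesis of the lemma holds for large $\nu$. So
at every $L$-point of $A[x]$ the connection $\theta+R_\nu(x)$ has an upper
triangular fundamental solution
\begin{equation}\label{defZ}
 Z\in\GL_n\big(L[u,u^{-1},(u-z)^{-1}]\big).
\end{equation}

\subsection{The Frobenius}
Choose closed intervals around $ps$ and around $s$ that do not contain
$\frac1e$. On the first we change basis by $(1-u/z)^{b-a}$, and on the second
by $(1-z/u)^{b-a}$. Both matrices tend to $1$, because $b-a\to0$ in $\ZZ_p$.
They turn the diagonal of $R_\nu(x)$ into $-a$ and $-b$, respectively. By
equation~\eqref{defZ}, lemma~\ref{NORMAL} applies on both intervals, with
$\psi=(1-u/z)^h$. Composing the changes of basis gives upper triangular
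matrices $S_\nu^\inn(x)$ and $S_\nu^\out(x)$ on the two circles such that
\begin{equation}\label{forms}
 R_\nu(x)^{S_\nu^\inn}=-a+X_\nu^\inn(x),\qquad
 R_\nu(x)^{S_\nu^\out}=-b+X_\nu^\out(x).
\end{equation}

For $(x,\eta)$ in a small ball in $\nn\oplus\ttt$, let
\[
 \Psi_\nu(x,\eta)=X_\nu^\out(x)-p\Ad\big((1+\eta)F\big)\big(X_\nu^\inn(x)\big)
 \in\nn .
\]
The power series $\Psi_\nu$ converge to $\Psi_\infty$. By lemma~\ref{NORMAL},
$\Psi_\infty(0,0)=N-p\Ad F(N)=0$, and the linear part of $\Psi_\infty$ is the
map in \ref{A2}. That map has an $A$-linear section. So, by the contraction
principle, $\Psi_\nu$ has a zero $(x_\nu,\eta_\nu)$ for large $\nu$, and these
zeros can be chosen to tend to $(0,0)$.

From now on we evaluate everything at $x=x_\nu$. Then $R_\nu\to R$, and
$S_\nu^\inn$ and $S_\nu^\out$ tend to $1$. Let $P'=(1+\eta_\nu)Fu^m$. We have
\[
 \theta P'-bP'=-pP'a,\qquad X_\nu^\out P'=pP'X_\nu^\inn .
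\]
The first equality is equation~\eqref{defb}. The second follows from
$\Psi_\nu(x_\nu,\eta_\nu)=0$, since $u^m$ commutes with $\nn$. So, by
equation~\eqref{forms}, the matrix
\begin{equation}\label{defP}
 P_\nu=S_\nu^\out\,P'\,\varphi(S_\nu^\inn)^{-1}
\end{equation}
satisfies $\theta P_\nu+R_\nu P_\nu=pP_\nu\varphi(R_\nu)$. Moreover
$P_\nu\to P$.

\subsection{The lattices}
For $\kappa=\kappa(\sigma)$, let $\Lambda_{\kappa,\nu}=\Lambda_\kappa$. For the
other $\kappa$, the matrix $R_\nu$ is regular at $z_\kappa$. Its formal
fundamental solution $Z_{\kappa,\nu}$ with value $1$ at $z_\kappa$ tends
coefficientwise to $(u/z_\kappa)^{-R}$, and we let
\[
 \Lambda_{\kappa,\nu}=Z_{\kappa,\nu}\,g_\kappa\,(u-z_\kappa)^{h_\kappa}\,
 A[\![u-z_\kappa]\!]^n .
\]
Every $\Lambda_{\kappa,\nu}$ is stable under $(u-z_\kappa)(\theta+R_\nu)$. By
lemma~\ref{FRAME} these lattices have frames $Y_\nu\to Y$. So the pairs
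$(R_\nu^{Y_\nu},P_\nu^{Y_\nu})$ are glued connections, and they tend to
$(R^Y,P^Y)$. At each $L$-point of $A$ they have the fundamental solution
$Y_\nu^{-1}Z\in\GL_n(\An[1/E])$.

The eigenvalues of the residue at $z_\kappa$ are the $h_{\kappa,i}$ if
$\kappa\neq\kappa(\sigma)$. If $\kappa=\kappa(\sigma)$ they are the
$h_{\kappa,i}+a_i-b_i$, and these are distinct for large $\nu$ by
equation~\eqref{alt}. This proves proposition~\ref{APPROX}, and with it
theorem~\ref{MAIN}.\qed

\section{Proof of theorem~\ref{RED}}\label{secred}

We begin with an observation that is also used in section~\ref{secglobal}.
Suppose that each $\alpha_\sigma$ has distinct entries and that
$p\geqslant n$. Then $\nn=0$, $N=0$, and $F$ is monomial. So \ref{A1},
\ref{A2}, and \ref{A3} hold for every ordering of the bases, with
$\gamma_{\sigma,i}=i$. In section~\ref{secproof} we can then take $x_\nu=0$ and
$\eta_\nu=0$.

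Let $K=\QQ_p$, $\pi=p$, and $c=c(V)$. If $c\in\{0,\infty\}$ then $V$ is
isomorphic to its unramified quadratic twist. Then $\overline V$ is irreducible
or scalar on inertia, contrary to our hypothesis. So $c\in L^\times$. Twisting
by $\chi$ multiplies $c$ by a power of $p$, so we may assume that
lemma~\ref{COMPARE} applies. Write $\varphi(x_2)=\mu x_1$. In the basis
$(cx_1,x_2)$ the datum of $V$ is adapted, with
\[
 F=\begin{pmatrix}0&\mu/c\\c&0\end{pmatrix},\qquad
 g_\kappa=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]
Let $\rho_\nu\to V$ be the resulting crystalline representations. For large
$\nu$ they are absolutely irreducible, have distinct weights, and have
reduction $\overline V$.

Equation~\eqref{defR} does not involve the entries of $F$, so $R_\nu$, $Z$,
$S_\nu^\inn$, and $S_\nu^\out$ are defined over $\QQ_p$. By
equation~\eqref{forms},
\[
 Z=S_\nu^\inn u^aH^\inn\ \text{ on the inner circle},\qquad
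 Z=S_\nu^\out u^bH^\out\ \text{ on the outer circle},
\]
with $H^\inn,H^\out\in\GL_2(\QQ_p)$ upper triangular.
Equations~\eqref{defb} and~\eqref{defP} give $P_\nu\varphi(Z)=ZC$ with
$C=(H^\out)^{-1}FH^\inn$. Since $H^\inn(H^\out)^{-1}$ is upper triangular,
\begin{equation}\label{trace}
 \tr C\in c\,\QQ_p .
\end{equation}

By lemma~\ref{CRYS}, $C$ is the crystalline Frobenius of $\rho_\nu$. We use two
results about two-dimensional crystalline representations with weights
$\{0,k-1\}$. First, by \cite{BLZ04}, if the trace of Frobenius has valuation
greater than $\lfloor\frac{k-2}{p-1}\rfloor$, then the reduction is induced
from $G_{\QQ_{p^2}}$, and so is irreducible or scalar on inertia. This applies
to a twist of $\rho_\nu$ if the two slopes of $C$ are equal. So the slopes are
distinct, and $v_p(\tr C)$ is the smaller one. Second, by theorem~1.10 in
\cite{LTXZ}, if $p\geqslant11$ and the reduction is as in theorem~\ref{RED},
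then both slopes lie in $\ZZ\cup(\frac l2+\ZZ)$. Theorem~\ref{RED} now follows
from equation~\eqref{trace}.\qed

\section{Proof of theorem~\ref{GLOBAL}}\label{secglobal}

We first approximate a whole neighborhood of a point in its potentially
crystalline locus.

\begin{lemma}\label{FAMILY}
Let $p\geqslant n$. Let $\rho$ be a de Rham representation with regular weights
whose inertial type is a sum of $n$ distinct tame characters. Then there are a
Tate algebra $A$ and continuous homomorphisms
$\boldsymbol\rho,\boldsymbol\rho_\nu:G_K\to\GL_n(A)$ with the following
properties.
\begin{enumerate}[leftmargin=*]
\item The specialization of $\boldsymbol\rho$ at the origin is $\rho$, and
every cocycle with class in $H^1_f(K,\ad\rho)$ is a derivative of
$\boldsymbol\rho$ at the origin.
\item We have $\boldsymbol\rho_\nu\to\boldsymbol\rho$ uniformly, and
$\boldsymbol\rho_\nu$ is crystalline with regular weights at every $L$-point of
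$A$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a twist, $\rho$ comes from a tame datum in which each $\alpha_\sigma$ has
distinct entries. Choose an extension $\kappa=\kappa(\sigma)$ of each $\sigma$,
and order the columns of $g_\kappa$ so that the entries of $h_\kappa$ decrease.
Then $\Lambda_\kappa$ is unchanged if we multiply $g_\kappa$ on the right by an
invertible lower triangular matrix. Order the basis so that the lower right
principal minors of $g_\kappa$ are non-zero. Then $g_\kappa$ can be taken upper
triangular and unipotent, and so can any of its lifts to $L[\epsilon]$. By the
observation in section~\ref{secred}, the datum is adapted.

Add $p^j$ times an independent variable to each non-zero entry of each
$F_\sigma$, to each entry above the diagonal of each $g_{\kappa(\sigma)}$, and
to each entry of the other $g_\kappa$. For large $j$ this is an adapted datum
over a Tate algebra, and it tends to the constant datum as $j\to\infty$. By
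lemma~\ref{FRAME} and proposition~\ref{CONT}, for a fixed large $j$ it has a
frame and a trivialization, which we can take to be the given ones at the
origin. This defines $\boldsymbol\rho$. Propositions~\ref{APPROX}
and~\ref{CONT} and lemma~\ref{CRYS} give the $\boldsymbol\rho_\nu$.

A lift of $\rho$ to $L[\epsilon]$ with class in $H^1_f$ becomes crystalline
over the same tame extension as $\rho$. By lemma~\ref{COMPARE} it comes from a
datum, a frame, and a trivialization over $L[\epsilon]$ that lift ours. By the
first paragraph, this datum is the specialization of our family along a tangent
vector. So the derivatives of $\boldsymbol\rho$ cover $H^1_f$. To cover the
coboundaries as well, we conjugate $\boldsymbol\rho$ and all
$\boldsymbol\rho_\nu$ by $1+pX$, where $X$ is a matrix of new variables.
\end{proof}

We turn to the theorem. After enlarging $L$, the representation $r$ extends to
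a homomorphism from $G_{M^+,\Sigma}$ to the group $\mathcal G_n(L)$ of
\cite{CHT08}. This defines the self-dual representation $\ad r$ of
$G_{M^+,\Sigma}$. We use three known facts.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item By local-global compatibility and purity \cite{Car12,Car14}, $r$
satisfies the hypotheses of lemma~\ref{FAMILY} at each place above $p$, and
$H^0(M^+_v,\ad r(1))=0$ at every finite place $v$.
\item By \cite{BC11}, $\dim H^0(M^+_v,\ad r)=\frac{n(n-1)}2$ for
$v\mid\infty$.
\item By the main theorem of \cite{Tho22}, the irreducibility hypothesis
implies that $H^1_f(M^+,\ad r)=0$.
\end{enumerate}
By (i) and local duality, $H^2(M_v^+,\ad r)=0$ for all finite $v$, and
$H^1=H^1_f$ at the finite places $v\nmid p$. At $v\mid p$ we have
$\dim H^1_f-\dim H^0=[M^+_v:\QQ_p]\frac{n(n-1)}2$. Neither $\ad r$ nor
$\ad r(1)$ has global invariants. So (ii), (iii), and the Greenberg--Wiles
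formula give $H^1_f(M^+,\ad r(1))=0$. The Poitou--Tate sequence then shows that
$H^2(G_{M^+,\Sigma},\ad r)=0$ and that the map
\begin{equation}\label{PT}
 H^1(G_{M^+,\Sigma},\ad r)\longrightarrow
 \bigoplus_{v\mid p}H^1(M^+_v,\ad r)/H^1_f(M^+_v,\ad r)
\end{equation}
is surjective.

Let $\mathscr X$ be the rigid generic fiber of the framed deformation ring of
the reduction of $r$, for homomorphisms from $G_{M^+,\Sigma}$ to $\mathcal G_n$
with the multiplier of $r$. Choose a place of $M$ above each $p$-adic place of
$M^+$, and let $\mathscr X_p$ be the product of the framed deformation spaces
at these places. The completed local rings of these spaces represent framed
deformations in characteristic zero (see section~1 of \cite{All16}). Since the
groups $H^2$ vanish, both spaces are smooth at $r$, and their tangent spaces
are the spaces of cocycles.

Lemma~\ref{FAMILY}, applied at each chosen place, gives a small polydisk
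$\mathscr D$ and analytic maps
$\boldsymbol\rho,\boldsymbol\rho_\nu:\mathscr D\to\mathscr X_p$. As local
coordinates on $\mathscr X_p$ we take suitable matrix entries of topological
generators of the local Galois groups. In these coordinates
$\boldsymbol\rho_\nu\to\boldsymbol\rho$ as power series. By
equation~\eqref{PT} and part~(1) of lemma~\ref{FAMILY}, the map
\[
 (r',X)\in\mathscr X\times\mathscr D\longmapsto r'|_p-\boldsymbol\rho(X)
\]
vanishes at $(r,0)$ and has surjective derivative there. By the contraction
principle, for large $\nu$ there are $L$-points $(r_\nu,X_\nu)\to(r,0)$ with
$r_\nu|_p=\boldsymbol\rho_\nu(X_\nu)$. By part~(2) of lemma~\ref{FAMILY},
$r_\nu$ is crystalline with regular weights at the chosen places. By conjugate
self-duality the same holds at all places above $p$.\qed

\end{document}
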